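# Limits of factors of IID on regular trees: the reconstruction threshold and quantum local algorithms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which finite-state Markov chains on the $d$-regular tree are weak limits of factors of IID. They are exactly those for which reconstruction is impossible after any positive amount of noise is added to the edges. We then show that every finitely dependent process of finite rank is such a limit. Consequently, on regular graphs of large girth, classical local algorithms reproduce the local statistics of every constant-round quantum local algorithm, including QAOA at any fixed depth.

## 1. Introduction

Fix $d\ge3$, put $b=d-1$, and let $T$ be the $d$-regular tree. Let $B_n$ be the ball of radius $n$ about a vertex $o$. For a directed edge $e=(u,v)$, let $\bar e=(v,u)$, and let $T_e$ be the component of the tail $u$ after the edge is deleted. Let $\partial_1e$ consist of the $b$ edges $(w,u)$ with $w\neq v$, and define $\partial_ke$ by iteration.

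A *process* is an $\mathrm{Aut}(T)$-invariant random family $(X_e)$ with values in a compact metric space. We write $X_v$ for the $d$ values on the edges with tail $v$. Vertex processes are the case where these values coincide.

A *factor of IID* is a measurable equivariant function of independent uniform vertex labels. A *block factor* is one that reads only a bounded ball. Let $\mathcal F$ be the class of weak limits of factors of IID. It consists of the local statistics that constant-round randomized algorithms can approach on $d$-regular graphs of large girth.

### Previous results

Gerencsér and Harangi [GH] bounded the mutual information between two vertices of a factor of IID. With Backhausz [BGH], they raised the problem of deciding which tree-indexed Markov chains are factors of IID. The known obstructions all apply to $\mathcal F$:

- the Kesten–Stigum bound $b\theta^2\le1$ on the second eigenvalue [Ly, BSV];
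- entropy inequalities [BS, GH, BGH];
- overlap-gap arguments for particular models [GS, RV].

For the ferromagnetic Ising model, following Nam, Sly and Zhang [NSZ], OpenAI [O1] proved that $b\theta^2\le1$ suffices for being a factor of IID. No criterion for general chains was known.

Statistical physics predicts that reconstruction marks the limit of equilibration by local dynamics [MM]. For related sampling results and obstructions in finite random models, see [GZ, JNZ, EMS].

### Markov fields

Let $A$ be a compact metric space, and let $\pi$ be an exchangeable law on $A^d$ with one-coordinate marginal $\alpha$. We may assume that $\alpha$ has full support. Let $K:A^2\to[0,\infty)$ be continuous and symmetric, with $\int K(a,a')\alpha(da')=1$ for all $a$.

For $t\in[0,1]$ put $K_t=1-t+tK$. The *Markov field* $\mu_t$ has, on each finite subtree $U$, the density
$$\prod_{\{e,\bar e\}\subset U}K_t(X_e,X_{\bar e})$$
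with respect to $\pi^U$. Taking $\pi$ on the diagonal gives all finite reversible Markov chains as $\mu_1$. Other choices give matchings, orientations and edge colourings.

Expanding the product shows that $\mu_{st}$ arises by running bond percolation with parameter $s$ and placing independent copies of $\mu_t$ on the clusters.

A field is *reconstructible* if $X_o$ is not independent of the tail $\sigma$-field. For finite $A$, this means $I(X_o;X_{T\setminus B_n})\not\to0$. By the percolation description, non-reconstructibility persists when $t$ decreases. Set
$$t_{\rm rec}=\sup\{t\in[0,1]:\mu_t\text{ is not reconstructible}\}.$$

**Theorem 1.**

(a) If $t\le t_{\rm rec}$, then $\mu_t\in\mathcal F$.

(b) If $A$ is finite and $t>t_{\rm rec}$, then $\mu_t\notin\mathcal F$. In particular, $\mu_t$ is not a factor of IID.

Taking $t=1$ characterizes the finite Markov fields in $\mathcal F$. This covers every degree, hard constraints and the critical case.

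For example, the threshold for the ferromagnetic Potts model with $q\ge5$ states is strictly below the Kesten–Stigum bound, by [Sl]. For the three-state symmetric channel, [O2] proves non-reconstruction whenever $b\theta^2\le1$. Taking $b=4$ and $\theta=-1/2$, we find that local algorithms 3-colour 5-regular graphs of large girth with an arbitrarily small fraction of monochromatic edges. Inequality (2.1) below rules this out for $d\ge6$.

### Finite dependence and quantum algorithms

A process is *finitely dependent* if, for some $r$, its restrictions to vertex sets at distance greater than $r$ are independent. Lyons [Ly, Question 2.2] asked whether such processes are factors of IID.

A finite-valued process has *finite rank* if the matrix $\mathbb P(U\cap V)$ has finite rank, where $U$ and $V$ range over the cylinder events of $T_e$ and $T_{\bar e}$.

**Theorem 2.** Every finitely dependent process of finite rank belongs to $\mathcal F$.

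In a *quantum local algorithm*, every vertex has a private register and $d$ message registers, all finite-dimensional and initialized in a fixed local state. Each vertex assigns its message registers to its edges in an independent uniform order. In each of finitely many rounds, all vertices apply the same quantum channel, and the two message registers on each edge are swapped. Each vertex then makes the same measurement with finitely many outcomes.

QAOA at any fixed depth is an example. To implement an edge phase, copy the qubits into the message registers in the computational basis, swap, apply half the phase at each end, swap back and uncopy.

**Corollary 3.** For every quantum local algorithm, radius $R$ and $\varepsilon>0$, there is a classical constant-round randomized algorithm with the following property. On every $d$-regular graph of sufficiently large girth, the two output laws on each ball of radius $R$ are within total variation distance $\varepsilon$.

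Thus, in the large-girth limit at any fixed degree, QAOA has no advantage over classical local algorithms for Max-Cut, Max-$k$-Cut, independent sets or any other local objective. Earlier work compared particular algorithms [Ha, BM, FGRV, A+, MRS] or proved obstructions common to both classes [FGG, CHM].

**Scope.** Our positive results concern $\mathcal F$. We do not prove that these processes are exact factors of IID. We also give no bound on the classical radius, so an advantage at a given moderate girth [FGRV, A+] is not excluded.

**Method.** Both halves of Theorem 1 rest on Proposition 7. It shows that, within $\mathcal F$, a perturbation of a stable fixed point of belief propagation cannot concentrate on a sparse set. Linearization then isolates the fixed point. Above the threshold, isolation contradicts the continuity of factors of IID under resampling. Below it, isolation lets a free-energy minimizer follow the path $\mu_t$. For Theorem 2, we approximate the process by projections of non-reconstructible Markov fields.

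We borrow the trifurcation count of Burton and Keane, Haagerup's path decomposition, Holley's free-energy method, and the cavity-method idea of treating messages as spins [MM, Chapter 19].

## 2. Three facts about $\mathcal F$

**Lemma 4.** Let $X\in\mathcal F$, and let $Z$ be an independent IID labelling. Every process $Y$ that is a measurable equivariant function of $(X,Z)$ lies in $\mathcal F$. Block factors are dense in $\mathcal F$.

*Proof.* By approximation, assume that $Y$ takes finitely many values. The conditional distribution of $Y_e$ given $(X,Z)$ on a large ball is $L^1$-close to the point mass at $Y_e$. Approximate it by a continuous map into probability vectors, average over the symmetries fixing $e$, and sample using fresh labels. This operation preserves factors of IID and is weakly continuous in the law of $X$. Taking $X$ constant gives the second assertion. ∎

For finite-valued vertex factors of IID and adjacent $u,v$, the edge–vertex inequality [BS, GH] states that
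$$I(X_u;X_v)\le \tfrac2d H(X_v).\tag{2.1}$$
It extends to $\mathcal F$ by continuity.

Given vertex sets $H$ and $R$, call $v$ a *fork* if three simple paths in $H$ leave $v$ through distinct neighbours, and each is infinite or ends in $R$. Put $\psi(s)=s/\log(e/s)$, which is increasing on $(0,1]$.

**Lemma 5.** If $(H,R)\in\mathcal F$, then
$$\mathbb P(o\text{ is a fork})\le\mathbb P(o\in R)+C_d\,\psi(\mathbb P(o\in H)).$$

*Proof.* Let $S$ be the union of the nontrivial simple paths in $H$ each of whose ends is infinite or lies in $R$. In $S$, all degrees are at least $1$, degrees outside $R$ are at least $2$, and forks have degree at least $3$. With $s=\mathbb P(o\in S)$ and $q=\mathbb P(u,v\in S)$ for adjacent $u,v$, this gives
$$\mathbb P(\text{fork})-\mathbb P(o\in R)\le dq-2s.$$

By Lemma 4, (2.1) applies to $S$. Mutual information is a sum of nonnegative terms $x\log(x/y)-x+y$, so
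$$q\bigl(\log(q/s^2)-1\bigr)\le\tfrac2d s\log(e/s).$$
If $dq>2s$, the left side is at least $q(\log(e/s)-C_d)$. Since $q\le s$, we obtain $dq-2s\le C_d\psi(s)$. ∎

For a Hilbert-space-valued process, write $\|Y\|_2^2=\mathbb E|Y_e|^2$. Consider operators
$$(JY)_e=\sum_{f\in\partial_1e}J_{ef}Y_f,\qquad \|J_{ef}\|\le C_0,$$
and put
$$\mathrm{In}_k(e)=\sum_f\|(J^k)_{ef}\|^2,\qquad \mathrm{Out}_k(f)=\sum_e\|(J^k)_{ef}\|^2.$$

**Lemma 6.** Fix $C_0$ and $\rho\in(0,1)$. There is a constant $C$, and for each $\Lambda\ge1$ an integer $n(\Lambda)$, with the following property. Let $Z,Z'$ be independent IID labellings. Let $J$ be a factor of $Z$ with $\mathrm{In}_k,\mathrm{Out}_k\le\Lambda\rho^k$ everywhere for $k\le n(\Lambda)$. Then every square-integrable factor $Y$ of $(Z,Z')$ satisfies
$$\|Y-\mathbb E[Y\mid Z]\|_2\le C\Lambda\|Y-JY\|_2 .$$

*Proof.* We first bound $J^k$ on $\ell^2$. Fix an end of $T$. A non-backtracking path first goes up towards this end and then goes down. Split $J=U+S+V$ into up–up, up–down and down–down transitions. Then
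$$J^k=U^k+V^k+\sum_{i+j=k-1}V^iSU^j .$$
The rows of $U^j$ have disjoint supports, as do the columns of $V^i$. Thus $\|U^j\|^2\le\sup\mathrm{In}_j$ and $\|V^i\|^2\le\sup\mathrm{Out}_i$. Hence
$$\|J^k\|\le C(k+1)\Lambda\rho^{k/2}\qquad(k\le n(\Lambda)).\tag{2.2}$$

Write $Y^\perp=Y-\mathbb E[Y\mid Z]=\sum_FY^F$ for the orthogonal Hoeffding decomposition in $Z'$, indexed by finite nonempty vertex sets. Mass transport gives
$$d\,\|Y^\perp\|_2^2=\sum_{F\ni o}\frac1{|F|}\,\mathbb E\sum_e|Y_e^F|^2 .$$
Since $(JY)^F=JY^F$, the bound (2.2) also holds in $\|\cdot\|_2$ for conditionally centred processes.

Choose $n=n(\Lambda)$ so that the right side of (2.2) is at most $1/2$ at $k=n$. The lemma follows from
$$Y^\perp=J^nY^\perp+\sum_{k<n}J^k(Y-JY)^\perp.\qquad∎$$

## 3. Perturbations of stable message fields

Fix $t<1$ and $\kappa>0$ with $\kappa\le K_t\le\kappa^{-1}$. The belief propagation map is
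$$\Phi(x_1,\dots,x_b)(a)=\frac{\int K_t(a_0,a)\prod_{i=1}^b x_i(a_i)\,d\pi(a_0,\dots,a_b)}{\int\prod_{i=1}^b x_i(a_i)\,d\pi(a_0,\dots,a_b)}.$$
Let $\Phi_k$ be its $k$-level iterate, with inputs indexed by $\partial_ke$. Write $|\cdot|$ for the norm of $L^2(\alpha)$.

A *message space* is a compact convex set $\Omega\subset C(A)$ with $\Phi(\Omega^b)\subset\Omega$, whose elements satisfy $\int x\,d\alpha=1$ and $\kappa\le x\le\kappa^{-1}$. By Cauchy–Schwarz, the first two derivatives of $\Phi$ on $\Omega^b$ are bounded from $L^2$ to $C(A)$.

In each single input, $\Phi$ is the normalization of a positive linear map whose image has bounded projective diameter. By Birkhoff's theorem [Bi], it strictly contracts Hilbert's projective metric. On $\Omega$ this metric is equivalent to the supremum norm. So, for some $\tau=\tau(\kappa)<1$,
$$|\Phi_k(x)-\Phi_k(x')|\le C\tau^k\sum_{f\in\partial_ke}|x_f-x'_f|.\tag{3.1}$$

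A *message field* is an $\Omega$-valued process $m$ satisfying $m_e=\Phi(m_{\partial_1e})$. For $f\in\partial_Le$, let $\ell(e,f)$ be the Lipschitz constant on $\Omega$ of $\Phi_L$ in input $f$, with the other inputs given by $m$.

Given $L$ and $\varepsilon_0>0$, put $w=\ell+\varepsilon_0$ and $Q_0=Q_0^*=1$, and define
$$Q_{j+1}(e)=\sum_{f\in\partial_Le}w(e,f)^2Q_j(f),\qquad Q^*_{j+1}(f)=\sum_{e:\,f\in\partial_Le}w(e,f)^2Q^*_j(e).$$
Call $m$ *stable* if, for some $L,\varepsilon_0$ and all integers $r\ge1$, $j\ge0$,
$$\mathbb EQ_j^r+\mathbb E(Q_j^*)^r\le C_r4^{-jr}.\tag{3.2}$$

**Proposition 7.** Let $m$ be stable, let $m'$ be $\Omega$-valued, and suppose $(m,m')\in\mathcal F$. Put $\delta=m'-m$ and $D=\mathbb E|\delta_e|^2$. If $|m'_e-\Phi(m'_{\partial_1e})|\le C_0D$ almost surely, then
$$\mathbb E|\delta_e|^4\le CD^{1+c}.$$
The constants $c,C>0$ depend only on $d,\kappa,C_0$ and the stability constants.

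*Proof.* We may assume that $D>0$ is small. Fix $k$ so that the coefficient in (3.1) is at most $1/16$, and then $p\ge4$ with $b^k2^{-p}\le1/4$. Fix $\vartheta\le b^{-k}$ so small that moving the other inputs by at most $\vartheta/\kappa$ changes $\ell$ by at most $\varepsilon_0$.

Put $N(s)=\mathbb P(|\delta_e|\ge s)$ and $\Theta=\sup_ss^pN(s)$. It suffices to show that $\Theta\le D^{1+\gamma}$ for a small constant $\gamma\in(0,1/4)$. Indeed,
$$\mathbb E|\delta_e|^4\le s^2D+C\Theta s^{-p},$$
and we can take $s=D^{\gamma/(p+2)}$.

Suppose that $\Theta>D^{1+\gamma}$. The constants below do not depend on $\gamma$. Choose $\eta\le1/\kappa$ with $\eta^pN(\eta)\ge\Theta/2$, and write $N=N(\eta)$. Since $\eta^2N\le D$,
$$\eta\ge cD^{\gamma/2},\qquad cD^{1+\gamma}\le N\le CD^{1-\gamma},\qquad D/\eta^2\le CD^{-\gamma}N.\tag{3.3}$$
Call $e$ *active* if $|\delta_e|\ge\vartheta\eta$. This has probability at most $2\vartheta^{-p}N$.

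*Step 1: many edges have three active predecessors.* By the choice of $\eta$, we have $b^kN(2\eta)\le N/2$. So with probability at least $N/2$, both $|\delta_e|\ge\eta$ and $|\delta_f|<2\eta$ for all $f\in\partial_ke$. On this event, at least three edges of $\partial_ke$ are active. Otherwise (3.1) would give $|\delta_e|\le5\eta/16+CD<\eta$.

*Step 2: a sparse set of endpoints.* Put $j=\lceil2\gamma\log(1/D)\rceil$ and $n=jL$. Call an active edge $e$ *terminal* if no edge of $\partial_1e\cup\dots\cup\partial_ne$ is active.

Behind a terminal edge, the weights $w$ bound the effect of changing the inputs from $m$ to $m'$ one at a time. Iteration and Cauchy–Schwarz give
$$\vartheta\eta\le Q_j(e)^{1/2}\Bigl(\sum_{f\in\partial_ne}|\delta_f|^2\Bigr)^{1/2}+C^jD .$$
For small $\gamma$, the last term is at most $D^{1/2}\le\vartheta\eta/2$. So, unless $Q_j(e)>3^{-j}$, the sum is at least $3^j(\vartheta\eta)^2/4$.

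Given $(m,m')$, mark the directed edges independently, marking $f$ with probability
$$\min\{1,\,2^{-j}|\delta_f|^2/(\vartheta\eta)^2\}.$$
Let $R$ contain the tails of all marked edges, and the tails of terminal edges $e$ with no marked edge in $\partial_ne$. Then
$$\mathbb P(o\in R)\le C\Bigl(2^{-j}D/\eta^2+\mathbb P(Q_j>3^{-j})+e^{-(3/2)^j/4}\Bigr)=o(N)$$
as $D\to0$. Here we used (3.3), the inequality $2\log2>1$, and a high moment in (3.2).

*Step 3: counting forks.* Let $H$ contain the radius-$k$ ball about the tail of every active edge. For each active $e$, also choose uniformly an active or marked edge in $\partial_1e\cup\dots\cup\partial_ne$, if there is one, and add the path between the two tails to $H$. By mass transport, $\mathbb P(o\in H)\le CjN\le D^{1/2}$.

Following the chosen paths from an active edge $e$ gives a simple path in $H\cap T_e$ that is infinite or ends in $R$. So the median of the three tails found in Step 1 is a fork. Therefore $\mathbb P(\text{fork})\ge cN$. Lemmas 4 and 5 now give
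$$cN\le o(N)+\frac{CjN}{\log(1/D)}\le o(N)+C\gamma N.$$
This is impossible if $\gamma$, and then $D$, is small enough. ∎

Under $\mu_t$, put $m_e^{[0]}=K_t(X_e,\cdot)$ and $m_e^{[n+1]}=\Phi(m^{[n]}_{\partial_1e})$. By Bayes' rule, $m_e^{[n]}$ is the conditional expectation of $K_t(X_e,\cdot)$ given the vertices of $T_e$ at depth at least $n$. This reverse martingale converges to a message field, the *tail message field*.

The conditional law of $X_o$ given $X_{T\setminus B_n}$ is $\pi$ weighted by the incoming messages $m^{[n]}$. Hence $\mu_t$ is non-reconstructible exactly when its tail message field is identically $1$.

## 4. Proof of Theorem 1(b)

We first record a fact about projective maps.

**Lemma 8.** Let $\Omega$ be a finite-dimensional compact convex set, let $x_0\in\Omega$, and let $\xi$ be a random point of $\Omega$ whose support affinely spans $\Omega$. Let $F=F_0/\lambda$ take values in a fixed Euclidean space, where $F_0,\lambda$ are affine and $C_0^{-1}\le\lambda\le C_0$ on $\Omega$. Then, with constants independent of $F$,
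$$\operatorname{Lip}(F)^2\asymp\operatorname{Var}F(\xi)\asymp\|F_0-\lambda F(x_0)\|^2 .$$

*Proof.* For any vector $z$, the map $G=F_0-\lambda z$ is affine and $F=z+G/\lambda$. All norms on the space of affine maps are equivalent, so
$$\operatorname{Lip}(F)^2\le C\|G\|^2\asymp\mathbb E|F(\xi)-z|^2.$$
For $z=F(x_0)$ and for $z=\mathbb EF(\xi)$, the right side is at most $C\operatorname{Lip}(F)^2$. ∎

Suppose now that $A$ is finite and that $\mu_{t'}\in\mathcal F$ for some $t'>t_{\rm rec}$.

**Step 1: $\mu_t\in\mathcal F$ for all $t<t'$.** Take a block factor approximating $\mu_{t'}$, and run percolation with parameter $t/t'$. Complete each cluster to a $d$-regular tree by attaching an imaginary half-tree at each closed edge. Give this half-tree fresh IID labels, stored at the endpoint in the cluster. Applying the rule to each completed cluster gives a factor of IID approximating $\mu_t$.

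**Step 2: a stable tail message field.** Under $\mu_t$, define
$$v(t)=\mathbb E\sum_{a\in A}\mathbb P(X_e=a\mid\text{tail of }T_e)^2 .$$
This is nondecreasing, by the percolation description. Fix $t\in(t_{\rm rec},t')$ at which it is differentiable, and let $m$ be the tail message field. It is nonconstant, and it lies in $\mathcal F$ by Lemma 4.

The restrictions of $X$ to $T_e$ and $T_{\bar e}$ have joint density $K_t(X_e,X_{\bar e})$ with respect to the product of their laws. By induction, $r$ disjoint half-trees have joint density between $\kappa^{r-1}$ and $\kappa^{1-r}$. We call this *quasi-independence*.

It follows that the support $\Sigma$ of $m_e$ satisfies $\Phi(\Sigma^b)\subset\Sigma$. As $\Phi$ is projective in each input, $\Omega=\operatorname{conv}\Sigma$ is a message space. It contains $\mathbb Em_e=1$. We use this $\Omega$.

For $f\in\bigcup_{L\ge1}\partial_Le$, define $v^f$ like $v(t)$, using the tail of $T_e\setminus T_f$. Close each edge with probability $u$. Revealing the closed edges can only increase the information about $X_e$. If $f$ is closed, all information from $T_f$ is lost. Apply these observations at finite depth and pass to the limit. For every finite set $F$ of such edges, we get
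$$v(t(1-u))\le v(t)-u(1-u)^{|F|}\sum_{f\in F}(v(t)-v^f).$$
Thus $\sum_f(v(t)-v^f)\le tv'(t)<\infty$.

Discarding $T_f$ replaces input $f$ of $\Phi_L$ by $1$. Call the resulting output $m_e^f$. Orthogonality of conditional expectations, quasi-independence and Lemma 8 give
$$v(t)-v^f\ge c\,\mathbb E|m_e-m_e^f|^2\ge c'\,\mathbb E\ell(e,f)^2 .$$
These constants do not depend on $L$. Indeed, the denominator of $\Phi_L$ is a positive linear functional of input $f$, so it varies by a factor of at most $\kappa^{-2}$ on $\Omega$.

Hence $b^L\mathbb E\ell^2\to0$. Using also (3.1), choose $L,\varepsilon_0$ with $w\le1/2$ and $b^L\mathbb Ew^2\le\kappa/8$.

We prove (3.2) by induction on $r$. The variable $Q_j(f)$ depends only on $T_f$, while $w(e,f)$ depends only on $T_e\setminus T_f$. In the expansion of $\mathbb EQ_{j+1}^r$, the terms involving a single $f$ therefore total at most $\frac124^{-r}\mathbb EQ_j^r$. The other terms total at most $C_r'4^{-jr}$, by quasi-independence and the bounds on lower moments. So $4^{jr}\mathbb EQ_j^r$ is bounded in $j$.

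The same proof applies to $Q_j^*(e)$, which depends only on $T_{\bar e}$. Thus $m$ is stable.

**Step 3: resampling.** Take $\Omega$-valued factors of IID $m^i=m^i(Z)$ converging in law to $m$. Using an independent labelling $Z'$, resample each label with probability $u$. Let $\delta^i$ be the resulting change in $m^i$. If $c_k$ is the squared norm of the degree-$k$ Hoeffding component of $m^i_e$, then
$$\|\delta^i\|_2^2=2\sum_k(1-(1-u)^k)c_k,\qquad \|\mathbb E[\delta^i\mid Z]\|_2^2=\sum_k(1-(1-u)^k)^2c_k .$$

Fix $0<D<\operatorname{Var}m_e$. For large $i$, choose $u$ so that $\|\delta^i\|_2^2=D$. Then $\|\delta^i-\mathbb E[\delta^i\mid Z]\|_2^2\ge D/2$. Every subsequential limit of $(m^i,m^i+\delta^i)$ is a pair of message fields in $\mathcal F$. By Proposition 7,
$$\limsup_i\mathbb E|\delta^i_e|^4\le CD^{1+c}.$$

Let $J^i_{ef}$ be the derivative of $\Phi$ in input $f$ at $m^i_{\partial_1e}$, restricted to the direction space of $\Omega$. Put $\rho=2^{-1/L}$. Call an edge *bad* if $\mathrm{In}_k$ or $\mathrm{Out}_k$ there is at least $\Lambda\rho^k$ for some $1\le k\le n(\Lambda)$.

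This is a closed local condition. For the limit field $m$, the chain rule bounds these sums by $CQ_{\lfloor k/L\rfloor}$ and $CQ^*_{\lfloor k/L\rfloor}$. So (3.2) gives $\limsup_i\mathbb P(\text{bad})\le C_r\Lambda^{-r}$ for every $r$.

Set to zero all entries of $J^i$ that involve a bad edge. The resulting operator $\hat J^i$ satisfies the hypotheses of Lemma 6. Both copies solve the message equation up to an error tending to zero in $L^2$. Taylor's formula therefore gives
$$D/2\le C\Lambda^2\limsup_i\|\delta^i-\hat J^i\delta^i\|_2^2\le C\Lambda^2\bigl(D^{1+c}+C_r\Lambda^{-r}\bigr).$$
Take $\Lambda=D^{-c/4}$, fix $r$ large, and let $D\to0$. This contradiction proves Theorem 1(b). ∎

## 5. Proof of Theorem 1(a)

Replacing $K$ by $K_{t_{\rm rec}}$, assume that $\mu_t$ is non-reconstructible for all $t<1$. Since $\mathcal F$ is closed, it suffices to treat $t\in[0,t_1]$ for a fixed $t_1<1$. All kernels $K_t$ then obey common positive upper and lower bounds. In this section, $\mathcal F$ denotes the compact set of $A$-valued limits of factors of IID.

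### A free energy

Let $G_n$ be the configuration model, a uniform matching of the $nd$ half-edges of $n$ vertices, with $n$ even.

An *algorithm* consists of a block factor and random configurations $X^n$ on the half-edges of $G_n$. We require that, for some fixed $r$, $X^n$ agrees with the rule at every vertex whose $r$-ball is a tree. The rule is applied to IID labels independent of $G_n$. The *law* of the algorithm is the law of the rule on $T$, and its *cost* is
$$\limsup_n\tfrac1n\,\mathbb E\,\mathrm{KL}\bigl(\mathrm{Law}(X^n\mid G_n)\,\big\|\,\pi^{\otimes n}\bigr).$$

For $\nu\in\mathcal F$, let $\mathcal E(\nu)\in[0,\infty]$ be the smallest limiting cost of algorithms whose laws tend to $\nu$. This function is lower semicontinuous. Let $\nu_1$ be the law of $X_e$, and define
$$\Delta_t(\nu)=\mathcal E(\nu)-\frac d2\,\mathbb E_\nu\log K_t(X_e,X_{\bar e})+\frac d2\Bigl(\iint K_t\,d\nu_1d\nu_1-1\Bigr).$$

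**Lemma 9.** $\Delta_t\ge0$.

*Proof.* Fix a half-edge configuration $x$ with empirical measure $\hat x$. Uniformly in $x$,
$$\mathbb E_{G_n}\prod_{\text{edges}}K_t\le e^{o(n)}\Bigl(\iint K_t\,d\hat x\,d\hat x\Bigr)^{nd/2}.$$
To see this, suppose first that $K_t$ depends only on a partition of $A$ into $q$ types. Obtain the matching by pairing consecutive half-edges in a uniform ordering. The resulting sequence of types is an IID sample from $\hat x$ conditioned on its exact type counts. That event has probability at least $(nd+1)^{-q}$, which proves the bound. For general $K_t$, approximate $\log K_t$ uniformly by step functions.

Since $\log z\le z-1$, the function
$$W=\sum_{\text{edges}}\log K_t-\frac{nd}2\Bigl(\iint K_t\,d\hat x\,d\hat x-1\Bigr)$$
satisfies $\mathbb Ee^W\le e^{o(n)}$ when $x\sim\pi^{\otimes n}$ is independent of $G_n$. The entropy variational inequality gives $\mathbb EW(G_n,X^n)\le\mathbb E\,\mathrm{KL}+o(n)$. Local empirical averages of an algorithm converge to those of its law, and the lemma follows. ∎

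Given $t$ and $\nu$, put $\lambda=1-\int K_t(\cdot,a)\,\nu_1(da)$. Call $\nu\in\mathcal F$ *$t$-critical* if the conditional law of $X_v$ given all other vertices is
$$\gamma_v(da)\ \propto\ \pi(da)\prod_{e:\ \mathrm{tail}(e)=v}e^{\lambda(a_e)}K_t(a_e,X_{\bar e}).$$

**Lemma 10.** Every local minimizer of $\Delta_t$ with finite value is $t$-critical.

*Proof.* Suppose that $\nu$ is not critical. Then some continuous function $g$ of a ball $B_R$, with $R\ge1$ and $|g|\le1$, satisfies $|\mathbb E_\nu(g-\gamma_og)|>c_0>0$.

Take algorithms with laws $\nu^i\to\nu$ and costs tending to $\mathcal E(\nu)$. For large $i$, the same inequality holds for $\nu^i$ with its own $\lambda^i$ and $\gamma^i$.

Using fresh labels, choose a block factor set $S$ of small density $\varepsilon$ whose points are more than $R$ apart. For instance, take the points of a sparse Bernoulli set that have no other point within distance $R$. On $G_n$, retain only the points whose $(r+R)$-balls are trees. Resample $X_v$ from $\gamma_v^i$ for each $v\in S$. This defines a new algorithm.

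Let $\Gamma$ be the Gibbs measure on $G_n$ with reference measure $\pi^{\otimes n}$, edge weights $K_t$ and half-edge weights $e^{\lambda^i}$. Given $(G_n,S)$, resampling lowers the relative entropy with respect to $\Gamma$ by
$$\mathbb E\,\mathrm{KL}\Bigl(\mathrm{Law}(X_S\mid X_{S^c})\Big\|\bigotimes_{v\in S}\gamma_v^i\Bigr)\ge\sum_{v\in S}\mathbb E\,\mathrm{KL}\bigl(\mathrm{Law}(X_v\mid X_{S^c})\|\gamma_v^i\bigr)\ge\frac{c_0^2}2|S| .$$
The last step is Pinsker's inequality applied to $g$. Averaging over $S$ can only lower the relative entropy further.

Up to an additive constant, this relative entropy per vertex is the algorithm's free energy with its quadratic term linearized at $\nu_1^i$. The linearization error is $O(\varepsilon^2)$. So a subsequential limit $\tilde\nu$ of the new laws satisfies
$$\Delta_t(\tilde\nu)\le\Delta_t(\nu)-c_0^2\varepsilon/2+C\varepsilon^2 .$$
Since $\tilde\nu\to\nu$ as $\varepsilon\to0$, the law $\nu$ is not a local minimizer. ∎

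### Isolation

Define the self-adjoint operators
$$\mathsf P_tx(a)=\int K_t(a,a')x(a')\,\alpha(da'),\qquad \mathsf Bx(a)=\mathbb E_\pi[x(a_1)\mid a_0=a].$$
On the mean-zero subspace of $L^2(\alpha)$, we have $\mathsf P_t=t\mathsf P_1$ and $\|\mathsf P_t\|\le t$. We claim that on this subspace, for some $\rho<1$ and uniformly in $t\le t_1$,
$$b^k\|(\mathsf P_t\mathsf B)^k\|^2\le C\rho^k.\tag{5.1}$$

It suffices to show that the compact operator $\mathsf B\mathsf P_1$ has spectral radius at most $b^{-1/2}$. This is the Kesten–Stigum argument. Otherwise $\mathsf B\mathsf P_t\varphi=z\varphi$ for some $t<1$, some nonzero mean-zero $\varphi$, and some $z$ with $b|z|^2>1$. Under $\mu_t$, put
$$W_n=(bz)^{-n}\sum_{f\in\partial_ne}\varphi(X_f).$$
Then $\mathbb E[W_n\mid X_e]=\varphi(X_e)$. At most $b^{n+i}$ pairs of edges have paths that merge after $i$ steps, and each such pair has covariance $O(|z|^{2i})$. So $W_n$ is bounded in $L^2$. A weak limit is tail-measurable and correlated with $X_e$, contradicting non-reconstruction.

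**Lemma 11.** Let $t_0\in[0,t_1]$. If $(t,\nu)$ is close enough to $(t_0,\mu_{t_0})$, with $t\le t_1$, and $\nu$ is $t$-critical, then $\nu=\mu_t$.

*Proof.* For positive continuous local weights, the single-site Gibbs equations imply the Gibbs equations on all finite sets [Ge, Theorem 1.33].

Define $m^{[n]}$ as in Section 3, with $\pi$ replaced by $\prod_ie^{\lambda(a_i)}\pi$ in $\Phi$. These messages lie in the closed convex hull $\Omega$ of the functions $K_{t_1}(a,\cdot)$. This is a message space for every $t\le t_1$.

Under the probability measure proportional to $K_t(X_e,X_{\bar e})^{-1}\nu$, the message $m_e^{[n]}$ is the conditional expectation of $K_t(X_e,\cdot)$ given the vertices at distance at least $n$ from $e$. It therefore converges to a limit $m'_e$, and $m'\in\mathcal F$ by Lemma 4. Writing $\delta=m'-1$, Jensen's inequality gives
$$D:=\mathbb E_\nu|\delta_e|^2\le C\,\mathbb E_\nu|m_e^{[n]}-1|^2 .$$
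For fixed $n$, the right side is continuous in $(t,\nu)$. At $(t_0,\mu_{t_0})$ it tends to zero with $n$, by non-reconstruction. Thus $D$ is as small as we wish. So is $\|\lambda\|_\infty$.

Given the tail, the law on a finite subtree has weights $K_t$ and $e^\lambda$ inside, and the incoming messages $m'$ on its boundary. It therefore suffices to show that $D=0$ and $\lambda=0$.

*The mean.* Write $\mathsf P=\mathsf P_t$. Both $\lambda$ and $\delta_e$ have $\alpha$-mean zero. Expanding the message equation gives
$$\delta_e=\mathsf P\lambda+\sum_{f\in\partial_1e}\mathsf{PB}(\lambda+\delta_f)+O\Bigl(|\lambda|^2+\sum_{f\in\partial_1e}|\delta_f|^2\Bigr).\tag{5.2}$$
Put $\phi=\lambda+\mathbb E\delta_e$, and let $\approx$ denote equality up to $O(D+|\lambda|^2)$. Expanding the law at one vertex gives $d\nu_1/d\alpha\approx1+(I+b\mathsf B)\phi$ in $L^1$. As $\mathsf P$ is bounded from $L^1$ to $L^\infty$, the definition of $\lambda$ and (5.2) give, in $L^2$,
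$$\lambda\approx-\mathsf P(I+b\mathsf B)\phi,\qquad \mathbb E\delta_e\approx\mathsf P\lambda+b\,\mathsf{PB}\phi .$$
Adding these yields $(I+\mathsf P)\phi\approx\mathsf P\lambda$. Hence
$$(I+UV)\phi\approx0,\qquad U=(I+\mathsf P)^{-1}\mathsf P^2,\quad V=I+b\mathsf B .$$

Both $U$ and $V$ are positive semidefinite and uniformly bounded. For $V$, note that $d\langle x,Vx\rangle=\mathbb E_\pi(\sum_ix(a_i))^2$. Therefore $I+UV$ has the uniformly bounded inverse
$$I-UV^{1/2}(I+V^{1/2}UV^{1/2})^{-1}V^{1/2}.$$
It follows that $\phi\approx0$ and $\lambda\approx0$. Since $\lambda$ is small,
$$|\lambda|+|\mathbb E\delta_e|\le CD.\tag{5.3}$$

*The fluctuations.* By (5.1), the constant message field $1$ is stable, uniformly in $t$. By (5.3), $|m'_e-\Phi(m'_{\partial_1e})|\le CD$. So Proposition 7 applies.

Lemma 6 applies to the constant operator $J_{ef}=\mathsf{PB}$, with $Y$ depending only on $Z'$. Its conclusion passes to weak limits. Using (5.2) and (5.3), we obtain
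$$D\le|\mathbb E\delta_e|^2+C\|\delta-J\delta\|_2^2\le C\bigl(D^2+\mathbb E|\delta_e|^4\bigr)\le C(D^2+D^{1+c}).$$
As $D$ is small, $D=0$. Then $\lambda=0$ by (5.3). ∎

### Continuation

Let $\mathcal S$ be the set of $t\in[0,t_1]$ for which $\mu_t\in\mathcal F$ and $\Delta_t(\mu_t)=0$. It contains $0$. It is closed, by lower semicontinuity and Lemma 9. We show that it is open.

Let $t_0\in\mathcal S$, and take a compact neighbourhood $\mathcal U$ of $\mu_{t_0}$ in $\mathcal F$ on which Lemma 11 applies. By Lemmas 9–11, $\mu_{t_0}$ is the only zero of $\Delta_{t_0}$ in $\mathcal U$. So the minimizers of $\Delta_t$ on $\mathcal U$ converge to $\mu_{t_0}$ as $t\to t_0$. For $t$ near $t_0$, they are interior points, hence critical, hence equal to $\mu_t$.

The two explicit terms of $\Delta_t(\nu)$ have bounded second derivatives in $t$. Their total first derivative is
$$-\frac d2\,\mathbb E_\nu\frac{K-1}{K_t}+\frac d2\iint(K-1)\,d\nu_1d\nu_1,$$
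which vanishes at $\nu=\mu_t$. Thus, for $s,t$ near $t_0$,
$$\Delta_s(\mu_s)\le\Delta_s(\mu_t)\le\Delta_t(\mu_t)+C(s-t)^2 .$$
Exchanging $s$ and $t$ shows that $\Delta_t(\mu_t)$ is constant near $t_0$. Hence $\mathcal S=[0,t_1]$, which proves Theorem 1(a). ∎

## 6. Proof of Theorem 2

Let $\nu$ be $r$-dependent and of finite rank. We construct non-reconstructible Markov fields whose projections approximate $\nu$. Theorem 1(a) then finishes the proof.

### Step 1: a tensor representation

For a cylinder event $U$ of $T_e$, let $y_U$ be the functional $V\mapsto\nu(U\cap V)$ on cylinder events of $T_{\bar e}$. It is invariant under the rooted automorphisms of $T_{\bar e}$, so these functionals can be identified across all edges.

They span a finite-dimensional space $\mathbb V$, on which we fix a Euclidean norm. The formula $\langle y_U,y_V\rangle=\nu(U\cap V)$, with the events placed on opposite sides of an edge, defines a nondegenerate symmetric bilinear form. Adjoints will refer to this form. It is nonnegative on the closed convex cone $\mathcal C$ generated by the $y_U$.

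Let $\mathbf 1$ correspond to the sure event. It is interior to $\mathcal C$, since $\mathbf 1\pm y_U\in\mathcal C$. Put
$$\operatorname{ms}(y)=\langle y,\mathbf 1\rangle,\qquad [y]=y/\operatorname{ms}(y),\qquad \Pi y=\operatorname{ms}(y)\mathbf 1 .$$
The base $\mathcal B=\{y\in\mathcal C:\operatorname{ms}(y)=1\}$ is compact. If $\dim\mathbb V=1$, the vertices are independent and the theorem is immediate. So assume $\dim\mathbb V\ge2$.

For each vertex state $x$ of positive probability, define a multilinear form by
$$M_x(y_{U_0},\dots,y_{U_b})=\nu(X_o=x,\ U_0,\dots,U_b),$$
where the $U_i$ are placed in the $d$ branches at $o$. With one argument omitted, we regard $M_x$ as a map $\mathcal C^b\to\mathcal C$. Contracting these tensors over a finite subtree, with $\mathbf 1$ on its boundary, gives the marginal of $\nu$. Moreover:

**(FD)** The map $\sum_xM_x$ sends $(\mathbf 1,\dots,\mathbf 1)$ to $\mathbf 1$, and its $r$-level iterate takes values in $\mathbb R\mathbf 1$.

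For inputs of the form $y_U$, the second statement is $r$-dependence. It extends to all inputs by multilinearity.

### Step 2: regularization and noise

Fix a small $\varepsilon>0$. Choose relative interior points $\xi_1,\dots,\xi_k$ of $\mathcal B$ that span $\mathbb V$, and weights $c_j>0$ with $\sum c_j\xi_j=\mathbf 1$. For $p\in(0,1)$, put
$$R_0=(1-2\varepsilon)I+\varepsilon\Pi,\qquad R_*=\varepsilon(1-p)\Pi,\qquad R_jy=\varepsilon pc_j\langle\xi_j,y\rangle\mathbf 1 .$$
Give each half-edge an extra symbol $\omega\in\{0,*,1,\dots,k\}$. For $a=(x,\omega_0,\dots,\omega_b)$, define
$$M'_a(y_0,\dots,y_b)=M_x(R_{\omega_0}y_0,\dots,R_{\omega_b}y_b).$$

We have $\sum_\omega R_\omega=(1-2\varepsilon)I+2\varepsilon\Pi$. So (FD) holds for $M'$ too: each occurrence of $\Pi$ replaces a vector by a multiple of $\mathbf 1$, which amounts to changing the inputs behind it. The $x$-marginal of the process defined by $M'$ does not depend on $p$, and it tends to $\nu$ as $\varepsilon\to0$.

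For inputs in $\mathcal B$, the vector $[M'_a(y_1,\dots,y_b)]$ does not depend on $p$. It equals $\xi_j$ if $\omega_0=j\in\{1,\dots,k\}$. It always lies in a fixed compact subset $\mathcal Z\ni\mathbf 1$ of the relative interior of $\mathcal B$.

Choose a compact convex neighbourhood $\mathcal Y$ of $\mathcal Z$ inside that relative interior. In the cone order,
$$c\mathbf 1\le y\le C\mathbf 1\qquad(y\in\mathcal Y).\tag{6.1}$$

For small $\eta>0$, define a random linear map $N$ by its values on $\mathcal B$:
$$Nz=\begin{cases}(z-\eta\mathbf 1)/(1-\eta)+\eta\zeta&\text{with probability }1-\eta,\\ \xi&\text{with probability }\eta.\end{cases}$$
Here $\zeta\in\ker(\operatorname{ms})$ has a smooth, compactly supported, centred density. The point $\xi$ has a positive smooth density on $\mathcal Y$ and mean $\mathbf 1$; an exponential tilt of the uniform law provides one.

The map $N$ preserves mass, and
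$$\mathbb EN=I,\qquad\mathbb E\|N-I\|^2\le C\eta.$$
For $z\in\mathcal Z$, the point $Nz$ lies in $\mathcal Y$ and has a positive Lipschitz density $q(y\mid z)$ there.

From now on, $c$ and $C$ may depend on $\varepsilon$, but not on $p$, $\eta$ or the block length $L$. Constants $C_L$ may also depend on $L$.

### Step 3: inward messages

Label each vertex of $T_e$ by a pair $(a,N)$. Starting from $\mathbf 1$ on $\partial_ne$, apply $NM'_a$ at each vertex to obtain a vector $Y_n$ on $e$.

The functions $\operatorname{ms}(Y_n)$ are consistent probability densities with respect to counting measure in the $a$'s and the product law of the $N$'s. They define a law $\mathsf Q$ on labellings. Under $\mathsf Q$, the sequence $[Y_n]$ is a bounded martingale. Let $y_e\in\mathcal Y$ be its limit, and let $\sigma$ be the law of $y_e$. Its mean is $\mathbf 1$.

Passing to the limit in the finite-depth densities shows that the root label and the $b$ subtrees have joint law
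$$\operatorname{ms}\bigl(M'_a(y_1,\dots,y_b)\bigr)\,da\,dN\,d\mathsf Q^{\otimes b},\qquad\text{with } y_e=N[M'_a(y_1,\dots,y_b)].\tag{6.2}$$

For $f\in\partial_Le$, let $s=s(f)$ consist of the $a$-labels at the $L$ vertices between $f$ and $e$, together with the messages entering this path from the side. Let $W_s$ be the linear map from $f$ to $e$ obtained from these data with all path noises replaced by $I$. On $\mathcal Y$, put
$$F_s(y)=[W_sy],\qquad F_s^*(y)=[W_s^*y].$$
Thus $F_s^*$ transmits a message in the opposite direction.

Scale $W_s$ so that $\operatorname{ms}(W_s\mathbf 1)=1$. By (6.1) and Lemma 8, $\operatorname{Lip}(F_s)$ is comparable to the norm of $W_s-\langle W_s^*\mathbf 1,\cdot\rangle W_s\mathbf 1$. Likewise, $\operatorname{Lip}(F_s^*)$ is comparable to the norm of its adjoint. Hence $\operatorname{Lip}(F_s)\asymp\operatorname{Lip}(F_s^*)$.

Iterating (6.2) and using (6.1) gives two further facts.

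1. The data $s$ and the labels in $T_f$ have joint density between $c$ and $C$ with respect to $\mathrm{Law}(s)\otimes\mathsf Q$.
2. The noises on the path, including the one at the tail of $f$, have density at most $C_L$ with respect to their product law.

**Lemma 12.** For every small $\eta$, there is $p\in(1/2,1)$ such that $\beta_L=b^L\,\mathbb E\operatorname{Lip}(F_s^*)^2$ satisfies
$$\sum_{L=1}^{L_0}\beta_L\le C+C_{L_0}\eta\qquad\text{for all }L_0.$$

*Proof.* Independently at each half-edge, with probability $u$, erase any symbol in $\{1,\dots,k\}$ to $*$. This changes $p$ to $p(1-u)$. By linearity, it replaces $y_e$ by its conditional expectation given the new labels. So $V(p)=\mathbb E|y_e|^2$ is bounded and nondecreasing. Choose $p\in(1/2,1)$ with $V'(p)\le C$.

Let $\mathcal G_f$ be generated by the labels after erasure at $f$ alone. For any finite set $F$ of inward edges, conditioning on the erasure coins gives
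$$V(p)-V(p(1-u))\ge u(1-u)^{|F|}\sum_{f\in F}\mathbb E\operatorname{Var}(y_e\mid\mathcal G_f).$$
Thus $\sum_f\mathbb E\operatorname{Var}(y_e\mid\mathcal G_f)\le C$.

Given $s$, the event $\omega_f\in\{1,\dots,k\}$ has probability at least $c$. Given this event and $\mathcal G_f$, each of the $k$ values has probability at least $c$, by (6.1). On the event, $y_e$ equals $F_s(\xi_{\omega_f})$ up to an error with second moment at most $C_L\eta$. Lemma 8 gives
$$\mathbb E\operatorname{Var}(y_e\mid\mathcal G_f)\ge c\,\mathbb E\operatorname{Lip}(F_s)^2-C_L\eta .$$
Sum over $f\in\partial_Le$ and $L\le L_0$. ∎

### Step 4: a Markov field

Define $\pi$ as follows. Sample $(a,y_0,\dots,y_b)$ from the probability measure
$$M'_a(y_0,\dots,y_b)\,da\prod_i\sigma(dy_i).$$
Let $z_i$ be the normalized vector obtained by omitting argument $i$. Give half-edge $i$ the state $(a_i,z_i,y_i)$, where $a_i=(x_i,\omega_i)$.

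This law is exchangeable. Its marginal has the form
$$\alpha=\langle z,y\rangle\,\hat\sigma(da_0,dz)\,\sigma(dy),$$
where $\hat\sigma$ is the law of $(a_0,[M'_a(y_1,\dots,y_b)])$ in (6.2). By (6.2), $\sigma$ has the positive continuous density $\sigma(y)=\int q(y\mid z)\,d\hat\sigma$. Put
$$K\bigl((\cdot,z,y),(\cdot,z',y')\bigr)=\frac{q(y'\mid z)\,q(y\mid z')\,\langle y,y'\rangle}{\sigma(y)\,\sigma(y')\,\langle z,y\rangle\,\langle z',y'\rangle}.$$
This kernel is continuous and symmetric. Its integral against $\alpha$ in the second variable is
$$\frac1{\langle z,y\rangle}\int q(y'\mid z)\langle y,y'\rangle\,dy'=1.$$
So $(\pi,K)$ defines a Markov field $X$. Index its messages by their direction of travel, so that $X_e=(a_e,z_e,y_{\bar e})$.

The field can be sampled in two stages.

**(i) Inward stage.** Sample $a_o$ and the labels in the $d$ branches at $o$ from $M'_{a_o}(y_0,\dots,y_b)\,da_o\,d\mathsf Q^{\otimes d}$. These labels determine all messages directed towards $o$, and they determine $X_o$.

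**(ii) Outward stage.** Moving away from $o$, compute $z_f$ on each outward edge $f$ from the messages entering its tail. Then set $y_f=Nz_f$, where a fresh $N$ is drawn with density
$$\langle Nz_f,y_{\bar f}\rangle/\langle z_f,y_{\bar f}\rangle\tag{6.3}$$
relative to its original law.

To verify this, write out the Markov density on a ball. The factors $\sigma$ cancel on internal edges. At a vertex $v\ne o$ with inward edge $e$, the vertex weight factors as
$$\operatorname{ms}\bigl(M'_{a_v}(y_{\partial_1e})\bigr)\,\langle z_e,y_{\bar e}\rangle.$$
The second factor cancels one denominator of $K$. What remains is the density of stage (i), given by (6.2), times the transition densities of stage (ii).

Since $\mathbb EN=I$, the $a$-marginal of $X$ is the process defined by $M'$. Also, the stage (i) labels in $B_j$ are independent of those outside $B_{j+r}$. Indeed, integrating out the $r$ intermediate levels makes their density factorize, by (FD).

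### Step 5: non-reconstruction

Write $\mathsf H(P,P')=\|\sqrt P-\sqrt{P'}\|_2$ for the Hellinger distance. Its square is jointly convex, and is subadditive over products.

We need one more property. Let $(P_u)$ be a family of densities, and let $g>0$ and $g'$ be probability densities in the parameter $u$. Then
$$\mathsf H^2\Bigl(\int gP_u,\int g'P_u\Bigr)\le4\int\frac{(g'-g)^2}g\ \cdot\ \sup_{u,u'}\mathsf H^2(P_u,P_{u'}).\tag{6.4}$$
To prove this, put $\bar P=\int gP_u$. By Cauchy–Schwarz,
$$\Bigl(\int(g'-g)(P_u-\bar P)\Bigr)^2\le4\bar P\int\frac{(g'-g)^2}g\bigl(\sqrt{P_u}-\sqrt{\bar P}\bigr)^2 .$$
Divide by $\bar P$, integrate, and use $\mathsf H^2\le\chi^2$ and convexity.

For an inward edge $e$, let $P^n_{e,y}$ be the law of $(y_{\bar f})_{f\in\partial_ne}$ in stage (ii), started from $y_{\bar e}=y$. It depends only on $y$ and the stage (i) labels in $T_e$. Put
$$\Lambda_n(e)=\sup_{y\ne y'}\frac{\mathsf H^2(P^n_{e,y},P^n_{e,y'})}{|y-y'|^2}.$$
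This is nonincreasing in $n$. It is bounded for $n=1$, because $q$ is positive and Lipschitz.

Let $\mathbf N$ denote the outward noises in the first $L$ levels, and put $S=\sum\|N-I\|$ over these noises. Under their product law, $\mathbb ES^2\le C_L\eta$.

Their actual density $g_y(\mathbf N)$ is a product of factors (6.3). Each factor has the form $1+\langle(N-I)z_f,y_{\bar f}\rangle/\langle z_f,y_{\bar f}\rangle$. Therefore
$$C_L^{-1}\le g_y\le C_L,\qquad |g_y-g_{y'}|\le C_LS\,|y-y'| .$$
The normalized vertex maps are smooth on $\mathcal Y$. So for fixed $\mathbf N$ and $f\in\partial_Le$, the map $y\mapsto y_{\bar f}$ has Lipschitz constant at most $\operatorname{Lip}(F^*_{s(f)})+C_LS$.

Now $P^{n+L}_{e,y}$ is the $g_y$-mixture of the products $\bigotimes_{f\in\partial_Le}P^n_{f,y_{\bar f}}$. Change $y$ to $y'$ first in the products, using convexity and subadditivity. Then change it in the mixing density, using (6.4). This gives
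$$\Lambda_{n+L}(e)\le\sum_{f\in\partial_Le}\bigl(4\operatorname{Lip}(F^*_{s(f)})^2+C_L\eta\bigr)\Lambda_n(f).$$
By fact 1 of Step 3,
$$\mathbb E_{\mathsf Q}\Lambda_{n+L}\le(C\beta_L+C_L\eta)\,\mathbb E_{\mathsf Q}\Lambda_n .$$

Choose $L_0$ large, then $\eta$ small, and then $p$ from Lemma 12. For some $L\le L_0$, the factor is at most $1/2$. Hence $\mathbb E_{\mathsf Q}\Lambda_n\to0$. The labels of each half-tree $T_e$ with $e$ inward have marginal law $\mathsf Q$ in stage (i), so the same convergence holds there.

Let $\mathcal I_j$ be the $\sigma$-field of the stage (i) labels outside $B_j$. For $n>j$, the field outside $B_n$ is generated from $\mathcal I_j$, the outward messages leaving $B_n$, and fresh randomness.

Fix $j$, and replace all outward messages leaving $B_j$ by $\mathbf 1$. Conditionally on stage (i), this changes the law of the messages leaving $B_n$ by an expected total variation distance that tends to zero as $n\to\infty$. After the replacement, that law depends only on $\mathcal I_j$. So for every bounded $h$ with $\mathbb Eh(X_o)=0$,
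$$\limsup_n\mathbb E\bigl|\mathbb E[h(X_o)\mid X_{T\setminus B_n}]\bigr|\le\mathbb E\bigl|\mathbb E[h(X_o)\mid\mathcal I_j]\bigr| .$$
The right side tends to zero as $j\to\infty$. Indeed, $h(X_o)$ is an $L^1$-limit of local functions of the stage (i) labels, and each of these is independent of $\mathcal I_j$ for large $j$.

Thus $X$ is non-reconstructible, and $X\in\mathcal F$ by Theorem 1(a). Its $x$-marginal also lies in $\mathcal F$, and it tends to $\nu$ as $\varepsilon\to0$. This proves Theorem 2. ∎

### Proof of Corollary 3

On $T$, the output of a quantum local algorithm is invariant. It is finitely dependent, because distant sets have disjoint light cones.

The swap channel on an edge is a finite sum of tensor products of linear maps acting on its two registers. Expand it in this way in each round, for one fixed edge. This writes $\mathbb P(U\cap V)$ as a sum of a bounded number of products $f(U)g(V)$, for any finite collection of cylinder events on the two sides. So the output has finite rank.

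By Theorem 2 and Lemma 4, some block factor matches its law on $B_R$ within total variation distance $\varepsilon$. On a graph of sufficiently large girth, both algorithms have the same radius-$R$ laws as on $T$. ∎
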